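# Spectral rigidity and Grunsky determinants of analytic domains

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

We show that the Dirichlet spectrum of an analytic convex plane domain determines the moduli of the Laurent coefficients of its exterior Riemann map. From this we deduce rigidity and uniqueness theorems that require neither closeness to a disk nor any hypothesis on the billiard.

Convexity can be relaxed. Let $\mathcal A$ be the class of bounded Jordan domains in $\mathbb C$ with real-analytic boundary whose curvature satisfies
$$\int_I\kappa\,ds>-\frac\pi2\qquad\text{for every boundary arc } I. \tag{1.1}$$
The sign is chosen so that $\kappa\ge0$ for convex domains. For $\Omega\in\mathcal A$, let
$$\Psi(w)=R\Big(w+b_0+\sum_{n\ge1}b_nw^{-n}\Big),\qquad R>0,$$
map $\{|w|>1\}$ conformally onto the exterior of $\Omega$. Write
$$\log\frac{\Psi(u)-\Psi(v)}{R(u-v)}=-\sum_{j,k\ge1}g_{jk}u^{-j}v^{-k},\qquad G_{pq}=\big(\sqrt{jk}\,g_{jk}\big)_{j\le p,\ k\le q}.$$
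The *Grunsky determinants* of $\Omega$ are the numbers $\tau_{pq}=\det(I-G_{pq}G_{pq}^*)$, with $\tau_{p0}=\tau_{0q}=1$. For example, $\tau_{1q}=1-\sum_{n\le q}n|b_n|^2$. The *heat invariants* of $\Omega$ are the coefficients of the short-time expansion of the Dirichlet heat trace. Throughout, a prime marks an object attached to a second domain $\Omega'$.

**Theorem 1.1.** *If $\Omega,\Omega'\in\mathcal A$ have the same heat invariants, then $R=R'$ and $\tau_{pq}=\tau'_{pq}$ for all $p,q$. In particular, $|b_n|=|b_n'|$ for every $n\ge1$.*

**Theorem 1.2.** *Let $(\Omega_t)_{t\in[0,1]}$ be a continuous family of Dirichlet isospectral domains in $\mathcal A$, each of which has an axis of symmetry. Then all of the $\Omega_t$ are congruent.*

Here continuity means that the boundaries have parametrizations depending continuously on $t$ in the uniform norm. The next theorem assumes no symmetry of the competing domain.

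**Theorem 1.3.** *Suppose that $\Omega\in\mathcal A$ satisfies one of the following conditions.*

1. *$b_n\ge0$ for every $n\ge1$.*
2. *There exists $C$ such that, for every $n$, the real and imaginary parts of $b_1,\dots,b_n$ generate a field of transcendence degree at least $2n-C$ over $\mathbb Q$.*

*Then every $\Omega'\in\mathcal A$ with the same heat invariants is congruent to $\Omega$.*

Condition (2) places no restriction on any finite set of coefficients. It holds for every member of a generic finite-dimensional affine family (Remark 8.1).

Osgood, Phillips and Sarnak [OPS] proved that isospectral sets of smooth plane domains are compact, and Sarnak [Sa] conjectured that their points are isolated. Even the absence of isospectral deformations is open for analytic convex domains [Z2, Problem 6]. De Simoi, Kaloshin and Wei [DKW] proved rigidity for the length spectrum among axially symmetric domains close to a disk. Theorem 1.2 treats the same symmetry class for the Laplace spectrum. It requires analyticity, which [DKW] does not, but it is global.

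Concerning uniqueness, Zelditch [Z1] and Hezari and Zelditch [HZ2] obtained spectral determination within classes of symmetric analytic domains that satisfy generic conditions on a bouncing ball orbit. Hezari and Zelditch [HZ1] also proved that nearly circular ellipses are determined among all smooth domains. We do not settle the analytic convex case completely, because we do not know whether the $\tau_{pq}$ always determine the arguments of the $b_n$ up to rotation and reflection.

Our starting point is the strategy that Hillairet and Judge [HJ] use to prove generic simplicity for ellipses: follow an analytic branch to a degenerate limit where it can be identified. Here the branches belong to an exterior problem with an Aharonov–Bohm flux, and the limit is that of zero energy.

Several other ingredients have precedents. Berry and Howls [BH] proposed that the late heat invariants carry global information. Eskin, Ralston and Trubowitz [ERT] used analyticity of a wave kernel on a covering space to recover Floquet spectra. Bardos, Lebeau and Rauch [BLR] studied analytic singularities of exterior wave traces. The role of the capacity $R$ in low-energy scattering is described in [CD]. Grunsky coefficients appear as polarization tensors in [CKL], and truncated Grunsky operators appear in the theory of the Coulomb gas [JV].

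The paper is organized as follows. In §2 we show that the heat invariants determine a resolvent trace on the universal cover of the exterior, up to an exponentially small error. In §3 we remove the error by using propagation of analytic singularities. In §4 we decompose according to the flux and isolate one analytic branch of solutions. In §5 we recover this branch from the trace. In §6 we continue it to limits in which the $\tau_{pq}$ appear, and this proves Theorem 1.1. Sections 7 and 8 contain the proofs of Theorems 1.2 and 1.3. Appendix A collects the facts that we need about the Grunsky matrix.

## 2. An exponential estimate from the heat invariants

Let $X$ be the universal cover of $\mathbb C\setminus\Omega$. It is a flat surface whose boundary is a line, which we parametrize by arclength $s$. Let $H$ and $H_\Omega$ be the non-negative Dirichlet Laplacians of $X$ and $\Omega$. Let $L$ be the perimeter, $\zeta(s)$ the boundary point, $\nu$ the normal pointing out of $\Omega$, and $h=\zeta\cdot\nu$.

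For a Dirichlet Laplacian $A$ on either side of the boundary, set
$$Q_A(\lambda)=\int_0^L h(s)\,\big[\partial_{\nu_1}\partial_{\nu_2}(A+\lambda^2)^{-4}\big](s,s)\,ds .$$
The normal derivatives act on the two variables of the kernel. They are well defined because $(A+\lambda^2)^{-2}$ maps $L^2$ into $H^4_{\rm loc}\subset C^1$.

Rellich's identity gives
$$Q_{H_\Omega}(\lambda)=2\sum_j\lambda_j(\lambda_j+\lambda^2)^{-4},$$
where the $\lambda_j$ are the Dirichlet eigenvalues. Taking Laplace transforms of the heat trace, we see that the heat invariants determine $Q_{H_\Omega}$ modulo $O(\lambda^{-\infty})$.

From now until the end of §6, the domains $\Omega,\Omega'\in\mathcal A$ have the same heat invariants.

**Proposition 2.1.** *There exists $c>0$ such that $Q_H(\lambda)-Q_{H'}(\lambda)=O(e^{-c\lambda})$ as $\lambda\to+\infty$.*

*Proof.* Fix $s$. On the rectangle $(-n,n)\times(0,n)$ consider the Dirichlet realization of
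$$A_{n,\varepsilon}=1-J^{-1}\partial_xJ^{-1}\partial_x-J^{-1}\partial_yJ\partial_y,\qquad J=1+\varepsilon y\,\kappa(s+\varepsilon x).$$
For $\varepsilon=1/\lambda$, this is the expression of $1+\lambda^{-2}H$ in Fermi coordinates dilated by $\lambda$. For $\varepsilon=-1/\lambda$, it is the expression of $1+\lambda^{-2}H_\Omega$, with the direction of $x$ reversed.

Since $\kappa$ is analytic, there is $c_0>0$ such that $A_{n,\varepsilon}$ is holomorphic in the complex disk $|\varepsilon|\le c_0/n$ and $|J-1|\le1/10$ there. The form of $JA_{n,\varepsilon}$ is then uniformly coercive. Take the derivative $\partial_{y_1}\partial_{y_2}$ of the kernel of $A_{n,\varepsilon}^{-4}$ at the origin, and integrate it against $h(s)\,ds$. Call the result $f_n(\varepsilon)$. By local elliptic regularity, $f_n$ is holomorphic and bounded on this disk, uniformly in $n$.

Coercivity persists after conjugation by $\exp(c\sqrt{x^2+y^2})$ if $c$ is small. Thus the resolvent decays exponentially away from the diagonal, uniformly in all parameters. We use the resolvent identity with a cutoff whose derivatives are supported at distance at least $n/2$ from the origin. Decreasing $c$, we obtain
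$$|f_n(\varepsilon)-f_{n-1}(\varepsilon)|\le Ce^{-cn}\qquad\text{for }|\varepsilon|\le c_0/n, \tag{2.1}$$
and, for $n\le c_0\lambda$,
$$\lambda^4Q_H(\lambda)=f_n(1/\lambda)+O(e^{-cn}),\qquad \lambda^4Q_{H_\Omega}(\lambda)=f_n(-1/\lambda)+O(e^{-cn}). \tag{2.2}$$

Write $f_n-f_n'=\sum_jd_{n,j}\varepsilon^j$ and put $d_{0,j}=0$. By (2.1) and Cauchy's estimates,
$$|d_{n,j}|\le C(n/c_0)^j,\qquad |d_{n,j}-d_{n-1,j}|\le Ce^{-cn}(n/c_0)^j .$$
Hence $d_j=\lim_nd_{n,j}$ exists. Choose $n=\lfloor c_0/(2|\varepsilon|)\rfloor$ and sum the Taylor remainders of the successive differences. For every fixed $K$, this gives
$$(f_n-f_n')(\varepsilon)=\sum_{j<K}d_j\varepsilon^j+O(|\varepsilon|^K).$$
For $\varepsilon=-1/\lambda$ the left side is $O(\lambda^{-\infty})$, by (2.2) and the hypothesis. So every $d_j$ vanishes.

It follows that, for $j\le cn/2$,
$$|d_{n,j}|\le C\sum_{m>n}e^{-cm}(m/c_0)^j\le Ce^{-cn}(n/c_0)^j,$$
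because $(m/n)^j\le e^{c(m-n)/2}$. Using the first Cauchy estimate for the remaining $j$, we find that
$$|(f_n-f_n')(\varepsilon)|\le C(e^{-cn}+2^{-cn/2}).$$
We conclude by taking $\varepsilon=1/\lambda$ and using (2.2). ∎

## 3. Analytic singularities on the universal cover

An *analytic ray* in $X$ is a unit-speed curve that is straight in the interior. At a contact with the boundary, it either reflects transversally according to the usual law or is differentiable and tangent to the boundary. The tangential component of its velocity is continuous on the set of contact times. In particular, an analytic ray may creep along a convex part of the obstacle.

We use the following consequence of Sjöstrand's propagation theorem [Sj]. That theorem is local, and so it applies on $X$.

**Theorem 3.1 (Sjöstrand).** *Let $u$ be an extendible distribution that solves the wave equation on $X\times(0,\infty)$ and vanishes on $\partial X\times(0,\infty)$. If $u$ is not analytic up to the boundary near $(x_0,t_0)$, then there is an analytic ray $\gamma:(0,t_0]\to X$ with $\gamma(t_0)=x_0$ whose graph lies in the analytic singular support of $u$.*

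The next lemma is the only place where (1.1) is used.

**Lemma 3.2.** *Let $\gamma:[0,T]\to X$ be continuous and an analytic ray on $(0,T]$. If its endpoints are the boundary points $s_0$ and $s_1$, then $|s_1-s_0|\ge T$.*

*Proof.* Consider an open straight segment in the interior of $X$ whose endpoints $a<b$ lie on $\partial X$. Its length is at most $b-a$. Since $X$ is simply connected, the segment and the arc $[a,b]$ bound a flat disk. By the Gauss–Bonnet formula, the two angles of this disk add up to $-\int_a^b\kappa\,ds$, which is less than $\pi/2$. So, when the segment is traversed from $a$ to $b$, the tangential velocity is positive at both ends.

A contact time that is not an endpoint of such a segment is not isolated, and the tangential velocity there is $\pm1$. Thus the tangential velocity never vanishes at a contact time, and it has the same sign at both ends of each interior segment. By continuity its sign is constant, say positive.

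Let $s(t)$ be the boundary coordinate at contact times, interpolated linearly in between. This function is continuous. It has slope at least $1$ along interior segments, and right derivative $1$ at each contact time that is a limit of later ones. Hence $s(T)-s(0)\ge T$. ∎

**Proposition 3.3.** *We have $Q_H(\lambda)=Q_{H'}(\lambda)$ for every $\lambda>0$.*

*Proof.* Let $N$ denote the normal derivative on $\partial X$, and put
$$B(t)=N\,\frac{\sin t\sqrt H}{\sqrt H}\,N^* .$$
This is a distribution in $t$ with values in operators with smooth kernels. We first show that $t\mapsto B(t;s,s)$ is analytic for $t>0$, uniformly in $s$.

Fix $T>0$ and a compact interval $I\subset\partial X$ of length less than $T/4$. For a finite measure $f$ on $I$, let $u_f$ be the wave that vanishes for $t<0$ and has Dirichlet data $\delta(t)f$. By Green's formula, $Nu_f=B(t)f$ for $t>0$. At time $t$ the support of $u_f$ is within distance $t$ of $I$, so a ray given by Theorem 3.1 starts from $I$. By Lemma 3.2, $Nu_f$ is therefore analytic near the closure of $\mathcal O=(T/2,2T)\times\operatorname{int}I$.

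The sets
$$\big\{f:\ |\partial^\beta Nu_f|\le k^{|\beta|+1}|\beta|!\ \text{ on }\mathcal O\text{ for all }\beta\big\},\qquad k\ge1,$$
are closed, convex and symmetric, and they cover the Banach space of measures on $I$. By Baire's theorem, one of them contains a ball about $0$. Taking $f=\delta_s$ proves the claim.

Let $b(t)$ be the difference between the values of $\int_0^Lh(s)B(t;s,s)\,ds$ for the two domains. It is analytic on $(0,\infty)$. The spectral theorem gives a signed measure $\mu$ on $[0,\infty)$, with $\int(1+k^2)^{-4}d|\mu|<\infty$, such that
$$b(t)=\int\frac{\sin tk}{k}\,d\mu(k),\qquad Q_H(\lambda)-Q_{H'}(\lambda)=\int\frac{d\mu(k)}{(k^2+\lambda^2)^4}.$$
The function
$$M(\lambda)=\int\Big(\frac1{k^2+\lambda^2}-\sum_{j=0}^2\frac{(1-\lambda^2)^j}{(k^2+1)^{j+1}}\Big)d\mu(k)$$
is holomorphic and polynomially bounded for $\operatorname{Re}\lambda\ge1$. It is the Laplace transform of a distribution that is supported in $[0,\infty)$ and equals $b$ on $(0,\infty)$. Its third derivative with respect to $\lambda^2$ is $-6(Q_H-Q_{H'})$.

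By Proposition 2.1, there is a polynomial $P$ of degree at most two such that $M(\lambda)-P(\lambda^2)=O(e^{-c\lambda})$ on the positive axis, for some $c>0$. The Phragmén–Lindelöf and Paley–Wiener theorems show that the inverse Laplace transform of $M(\lambda)-P(\lambda^2)$ vanishes for $t<c$. It is analytic for $t>0$, so it vanishes identically. Thus $M(\lambda)=P(\lambda^2)$, and the proposition follows. ∎

## 4. The exterior problem with a flux

After translating the two domains and applying a common homothety, we may assume that both contain $0$ and have closure in the open unit disk. In particular, $R<1$. We apply Proposition 3.3 to the domains in this position.

Write $\zeta=re^{i\theta}$ and $z=\lambda^2/4$. A function on $X$ has *flux* $\alpha\in\mathbb C$ if the deck transformation multiplies it by $e^{2\pi i\alpha}$. For $r\ge1$, its *$m$-th mode* is the coefficient of $e^{i(\alpha+m)\theta}$. We use the rescaled Bessel functions
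$$I_a(r)=\sum_{j\ge0}\frac{z^jr^{a+2j}}{j!\,\Gamma(a+j+1)} .$$

Let $\mathcal B$ be the set of triples $(\alpha,\xi,z)$, with $\alpha\notin\mathbb Z$ and $\xi z\ne0$, for which there is a nonzero solution of $\Delta u=4zu$ that has flux $\alpha$, vanishes on $\partial X$, and whose $m$-th mode is a multiple of
$$I_{-\alpha-m}-\xi z^mI_{\alpha+m} \tag{4.1}$$
for every $m\in\mathbb Z$. When $z>0$ and $\xi=z^\alpha$, the function (4.1) is a multiple of the decaying Bessel function $K_{\alpha+m}(\lambda r)$. We will, however, treat $\xi$ as an independent variable. Relabelling the modes and rescaling give
$$(\alpha+1,\xi,z)\in\mathcal B\iff(\alpha,\xi/z,z)\in\mathcal B, \tag{4.2}$$
$$(\alpha,\xi,e^{2t}z)\in\mathcal B(\Omega)\iff(\alpha,e^{-2t\alpha}\xi,z)\in\mathcal B(e^t\Omega). \tag{4.3}$$

To pass through $\alpha=0$, we introduce
$$\ell_+=\frac{1-\xi}{\alpha},\qquad \ell_-=\frac{\xi^{-1}-1}{\alpha},\qquad\text{so that}\qquad \alpha=\frac1{\ell_+}-\frac1{\ell_-},\quad \xi=\frac{\ell_+}{\ell_-}.$$
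For $m\ge1$ put
$$A_m(\alpha)=\Gamma(1-m-\alpha)(I_{-m-\alpha}-z^mI_{m+\alpha}),\qquad B_m(\alpha)=\alpha\,\Gamma(1-m-\alpha)I_{m+\alpha}.$$
Up to nonzero factors, the functions (4.1) are
$$y_0=\frac{I_{-\alpha}-I_\alpha}{\alpha}+\ell_+I_\alpha,\qquad y_{\pm m}=A_m(\pm\alpha)+z^m\ell_\pm B_m(\pm\alpha). \tag{4.4}$$
Since $I_{-m}=z^mI_m$, these expressions are holomorphic at $\alpha=0$. Moreover,
$$A_m=r^{-m-\alpha}(1+O(z)),\qquad B_m=\beta_m(\alpha)r^{m+\alpha}(1+O(z)),\qquad \beta_m(\alpha)=\frac{\alpha\,\Gamma(1-m-\alpha)}{\Gamma(1+m+\alpha)} .$$
The error terms and their $r$-derivatives are $O(z)$ uniformly in $m$, for bounded $r\ge1$ and for $\alpha$ in a compact set that contains no nonzero integer. Away from $\alpha=0$ this is read off from the series, and near $\alpha=0$ it follows from the maximum principle. The numbers $\beta_m$ decay faster than exponentially, and $\beta_m(0)$ is real and nonzero.

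Let $U$ be the region between $\partial\Omega$ and the unit circle. Given $f$ of flux $\alpha$ on the circle, let $u_f$ solve $\Delta u=4zu$ in $U$, with boundary value $f$ on the circle and $0$ on $\partial\Omega$. Set $\Lambda f=\partial_ru_f|_{r=1}$. By coercivity there is $\delta>0$ such that $\Lambda$, written in terms of modes, is holomorphic for $|\operatorname{Im}\alpha|<2\delta$ and $|z|<\delta$. It differs from multiplication by $|m|$ by a compact operator from $H^{1/2}$ to $H^{-1/2}$.

Define $T:H^{1/2}\to H^{-1/2}$ by
$$(Tf)_m=y_m(1)(\Lambda f)_m-\partial_ry_m(1)f_m .$$
For small $z$, this is a Fredholm operator of index zero that depends holomorphically on $(\alpha,\ell_+,\ell_-,z)$. For $\alpha\notin\mathbb Z$ and $\xi z\neq0$, it fails to be invertible exactly on $\mathcal B$. Indeed, $Tf=0$ says that $u_f$ extends beyond the circle with modes proportional to the $y_m$. The series of these modes converges by the estimates above.

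**Lemma 4.1.** *Let $z=0$. If $\alpha\notin\mathbb Z$, then $T$ is invertible except at*
$$\xi=\xi_0(\alpha):=R^{-2\alpha}\,\frac{\Gamma(1+\alpha)}{\Gamma(1-\alpha)} ,$$
*where it has a kernel. If $\alpha=0$, it has a kernel for exactly one value of $\ell_+$.*

*Proof.* Let $\alpha\notin\mathbb Z$. In the coordinate $w=\Psi^{-1}(\zeta)$, a harmonic function of flux $\alpha$ that vanishes on the boundary has the form
$$\sum_{n\in\mathbb Z}f_n\,(w^{\alpha+n}-\bar w^{-\alpha-n}).$$
At $z=0$, the conditions (4.4) allow only the powers $\zeta^{\alpha-j}$ and $\bar\zeta^{-\alpha-j}$ with $j\ge0$. Hence $f_n=0$ for $n\ne0$. The zeroth mode of $w^\alpha-\bar w^{-\alpha}$ is $(r/R)^\alpha-(r/R)^{-\alpha}$, and this gives the value $\xi_0$.

For $\alpha=0$, the only candidate is $\log|w|$. Its zeroth mode is $\log(r/R)$, and this fixes $\ell_+$. ∎

We perturb such roots with the following form of Rouché's theorem.

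**Lemma 4.2.** *Let $T_\infty(x)=T_0+xT_1$ be Fredholm of index zero, with $T_1$ of rank one. Suppose that it fails to be invertible at exactly one point $x_0$. Let $\mathcal K$ be a compact neighbourhood of $x_0$. Then every holomorphic family that is uniformly close enough to $T_\infty$ on a fixed neighbourhood of $\mathcal K$ fails to be invertible at exactly one point of $\mathcal K$. This root depends holomorphically on any further holomorphic parameter.*

*Proof.* For $x_1\ne x_0$, the function $\det(T_\infty(x)T_\infty(x_1)^{-1})$ is affine, so its zero at $x_0$ is simple. Near $x_0$, a Schur complement reduces the problem to a finite matrix whose determinant has a simple zero. Apply Rouché's theorem and the implicit function theorem to this determinant. Away from $x_0$, invertibility is an open condition. ∎

For small $z$, we obtain a holomorphic root $\xi_*(\alpha,z)$ with $\xi_*(\alpha,0)=\xi_0(\alpha)$. It is defined for $\alpha$ near any given compact subset of $\{|\operatorname{Im}\alpha|<2\delta\}\setminus\mathbb Z$. We call it the *zeroth branch*. If we use $\ell_+$ as the unknown, we see that $\ell_*=(1-\xi_*)/\alpha$ is also holomorphic near $\alpha=0$. Thus
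$$\xi_*(\alpha,z)=e^{\alpha\varphi(\alpha,z)},$$
where $\varphi$ is holomorphic near $[-\tfrac23,\tfrac23]\times\{0\}$ and real on this set.

**Lemma 4.3.** *The function $\varphi$ is even in $\alpha$.*

*Proof.* Let $0<|\alpha|\le2/3$ be real, let $z$ be small, and let $\xi$ be close to $\xi_0(\alpha)$. Since $R<1$, none of the $y_m(1)$ vanishes. So $T$ is invertible if and only if $\Lambda-\operatorname{diag}(\partial_ry_m(1)/y_m(1))$ is. The bilinear transpose of this last operator is the same operator with parameters $(-\alpha,1/\xi,z)$ and with $m$ replaced by $-m$. Hence $\xi_*(-\alpha,z)=1/\xi_*(\alpha,z)$. ∎

## 5. Recovering the zeroth branch

The trace $Q_H$ involves only the values $\xi=z^\alpha$, and it is averaged over $\alpha$. We separate the variables by continuing it to distant sheets of $\log z$.

**Proposition 5.1.** *We have $R=R'$ and $\varphi=\varphi'$.*

*Proof.* **Step 1: a formula for the trace.** Let a dot denote the derivative at $t=0$ when $\Omega$ is replaced by $e^t\Omega$. The operator $\dot\Lambda$ is smoothing. For real $\alpha$ and $z$, Hadamard's formula reads
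$$\langle\dot\Lambda f,g\rangle=\int_0^Lh\,\partial_\nu u_f\,\overline{\partial_\nu u_g}\,ds .$$
Define $\Pi(\alpha,\xi,z)=\operatorname{Tr}(T^{-1}\dot T)$.

For real $\alpha$, let $H_\alpha$ and $H_\alpha^U$ be the Dirichlet Laplacians with flux $\alpha$ on $\mathbb C\setminus\Omega$ and on $U$. Let $z>0$ and $\xi=z^\alpha$, and write $Pf=u_f$. Matching Cauchy data on the unit circle gives, on $U$,
$$(H_\alpha+\lambda^2)^{-1}-(H_\alpha^U+\lambda^2)^{-1}=P\Big(\Lambda-\operatorname{diag}\frac{\partial_ry_m(1)}{y_m(1)}\Big)^{-1}P^* .$$
Together with Hadamard's formula, this yields
$$Q_{H_\alpha}-Q_{H_\alpha^U}=-\frac16\Big(\frac{d}{d\lambda^2}\Big)^3\Pi(\alpha,z^\alpha,z).$$

Choose an even $\chi\in C_0^\infty(-\tfrac23,\tfrac23)$ whose integer translates add up to $1$. Note that $\chi=1$ near $0$. The Floquet decomposition gives $Q_H=\int\chi\,Q_{H_\alpha}\,d\alpha$. The function $\int\chi\,Q_{H_\alpha^U}\,d\alpha$ is holomorphic in $z$ near $0$, because the operators $H_\alpha^U$ have a positive lower bound. Set
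$$F(\omega)=\int\chi(\alpha)\,\Pi(\alpha,e^{\alpha\omega},e^\omega)\,d\alpha .$$
By Proposition 3.3, there is a function $E$, holomorphic near $0$, such that
$$F(\omega)-F'(\omega)=E(e^\omega) \tag{5.1}$$
for all sufficiently negative $\omega$.

**Step 2: continuation in $\omega$.** Let $\alpha\in[-\tfrac23,\tfrac23]$. The compression $T_\perp$ of $T$ to the nonzero modes is coercive at $z=0$. It is therefore invertible when $z$, $z\ell_+$ and $z\ell_-$ are small. Its Schur complement is a scalar $d=d_0+\ell_+d_1$, and
$$\Pi=\operatorname{Tr}(T_\perp^{-1}\dot T_\perp)+\dot d/d . \tag{5.2}$$
The first term, the functions $d_0,d_1$ and their dotted derivatives are holomorphic in $(\alpha,z,z\ell_+,z\ell_-)$. At $z=0$, Lemma 4.1 shows that $d=d_1\cdot(\ell_+-\ell_*(\alpha,0))$ with $d_1\ne0$.

For large $C$, consider the connected region
$$\mathcal R=\{\omega:\ \operatorname{Re}\omega<-C,\ \ |\omega|<e^{-\operatorname{Re}\omega/6}\}.$$
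If $\omega\in\mathcal R$, $z=e^\omega$ and $\xi=e^{\alpha\omega}$, then
$$|\ell_\pm|\le|z|^{-5/6},\qquad |\ell_+-\ell_*(\alpha,0)|\ge\frac{|e^{\alpha\operatorname{Re}\omega}-e^{\alpha\varphi(\alpha,0)}|}{|\alpha|}\ge c>0 .$$
Hence $|d|\ge c(1+|\ell_+|)$, with a smaller $c$. So $F$ is holomorphic in $\mathcal R$, and (5.1) holds there.

Expand (5.2) in powers of $z$ at fixed $(\alpha,\ell_+,\ell_-)$. For every $K$, we obtain, uniformly for $\omega\in\mathcal R$,
$$\Pi=\sum_{n<K}z^n\Pi_n+O(|z|^{K/6}). \tag{5.3}$$
Each $\Pi_n$ is a polynomial in $\ell_+$, $\ell_-$ and $(\ell_+-\ell_*(\alpha,0))^{-1}$, with coefficients analytic in $\alpha$.

**Step 3: removing the pole.** By (4.3), we have $\dot\varphi=-2(1-z\partial_z\varphi)$. So the polar part of $\Pi$ along the zeroth branch is
$$S=\frac{-\dot\ell_*}{\ell_+-\ell_*}=\frac{-2\alpha(1-z\partial_z\varphi)}{1-\xi e^{-\alpha\varphi}} .$$
It has an expansion of the form (5.3), with coefficients $S_n$. For $\alpha\ne0$, the rational function $\xi\mapsto\Pi_n-S_n$ has no pole at $\xi_0(\alpha)$. Thus
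$$\Pi_n-S_n=\sum_ja_j(\alpha)\,\xi^j$$
is a Laurent polynomial. Its coefficients are meromorphic near $[-\tfrac23,\tfrac23]$, with poles only at $0$. When $\xi=e^{\alpha\omega}$ the sum is regular at $\alpha=0$. We may therefore replace each $a_j(\alpha)$ by the distribution $a_j(\alpha+i0)$ when we integrate it.

Fix an irrational $\sigma>6$, and let $\omega$ tend to infinity along the sequence
$$\omega_k=-\sigma\log k+2\pi ik,\qquad z=k^{-\sigma}. \tag{5.4}$$
This sequence lies in $\mathcal R$ for large $k$. We claim that, along it, $\int\chi\,a_j(\alpha+i0)e^{j\alpha\omega}d\alpha$ is a fixed polynomial in $\omega$, up to $O(k^{-\infty})$.

For $j=0$ the integral is constant. For $j\ne0$, differentiating enough times in $\omega$ removes the pole. Integration by parts then bounds the derivative by $C_Me^{|j\operatorname{Re}\omega|}|\omega|^{-M}$ for every $M$. Integrating back along vertical lines from $+i\infty$ proves the claim.

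Consequently, to any finite order along (5.4), the integral of $\chi\cdot(\Pi-S)$ contributes only monomials $z^n\omega^j$ with $j\ge0$.

**Step 4: the negative powers of $\omega$.** By Lemma 4.3 and the geometric series,
$$\int\chi S\,d\alpha=E_1(z)-4W,\qquad W=\sum_{j\ge1}\int_0^\infty\chi(\alpha)\,\alpha\,(1-z\partial_z\varphi)\,e^{j\alpha(\omega-\varphi)}\,d\alpha,$$
where $E_1$ is holomorphic near $0$. Write $\varphi=\sum_n\varphi_n(\alpha)z^n$. At fixed $\omega$, the coefficient $W_n$ of $z^n$ in $W$ is a finite sum of terms
$$\sum_{j\ge1}j^m\int_0^\infty\chi(\alpha)\,\alpha^{m+1}a(\alpha)\,e^{j\alpha(\omega-\varphi_0(\alpha))}\,d\alpha, \tag{5.5}$$
with $a$ analytic and even.

The exponential has modulus at most $1$, and each integration by parts gains a factor $O(1/(j|\omega|))$. The first $m+1$ boundary terms vanish, so all of the resulting sums over $j$ converge. Hence (5.5) has an asymptotic expansion in negative powers of $\omega$. If $a=c\,\alpha^{2l}+O(\alpha^{2l+2})$, the expansion starts with
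$$c\,(m+2l+1)!\,\Big(\sum_{j\ge1}j^{-2l-2}\Big)(-\omega)^{-m-2l-2}. \tag{5.6}$$

Along (5.4), the monomial $z^n\omega^j$ has size $k^{j-n\sigma}$. These exponents are pairwise distinct. So (5.1) and Step 3 imply that $W_n$ and $W_n'$ have the same expansion for every $n$.

For $n=0$, we have
$$W_0=\frac{\pi^2}{6}\,(\omega-\varphi_0(0))^{-2}+O(\omega^{-4}).$$
Thus $\varphi_0(0)=\varphi_0'(0)$. By Lemma 4.1 this gives $R=R'$, and then $\varphi_0=\varphi_0'$.

Suppose that $n\ge1$ is the first index with $\varphi_n\ne\varphi_n'$. Then
$$W_n-W_n'=-\sum_{j\ge1}\int_0^\infty\chi\,\alpha\,(n+j\alpha)(\varphi_n-\varphi_n')\,e^{j\alpha(\omega-\varphi_0)}\,d\alpha .$$
If $\varphi_n-\varphi_n'$ vanishes to order exactly $2l$ at $0$, then (5.6) shows that the coefficient of $\omega^{-2l-2}$ is nonzero. This is a contradiction. ∎

## 6. Limits of branches and Grunsky determinants

We now continue the zeroth branch towards the integer flux $p$. There the $p$-th mode interacts with the modes $-1,-2,\dots$ in turn. The following lemma describes the limiting problems.

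**Lemma 6.1.** *Let $p,k\ge1$ and $a,b\in\mathbb C$. Consider harmonic functions on the exterior of $\Omega$ that vanish on $\partial\Omega$ and whose $m$-th mode is a multiple of*

- *$r^{|m|}$ for $-k<m<p$,*
- *$(r/R)^{-p}+a(r/R)^p$ for $m=p$,*
- *$(r/R)^{-k}+b(r/R)^k$ for $m=-k$,*
- *$r^{-|m|}$ for all other $m$.*

*A nonzero function of this kind exists if and only if*
$$\tau_{p-1,k-1}+a\,\tau_{p,k-1}+b\,\tau_{p-1,k}+ab\,\tau_{pk}=0. \tag{6.1}$$

*Proof.* The boundary condition, together with the conditions on the modes $m=0$, $m>p$ and $m<-k$, says that
$$u=\sum_{n=1}^pf_n(w^n-\bar w^{-n})+\sum_{n=1}^ke_n(\bar w^n-w^{-n}).$$
Extend $f$ and $e$ by zero. Using the Faber polynomials (A.1), we rewrite this as
$$u=\sum_nf_n\Phi_n(\zeta)+\sum_ne_n\overline{\Phi_n(\zeta)}-\sum_{j\ge1}\hat f_j\bar w^{-j}-\sum_{j\ge1}\hat e_jw^{-j},$$
where
$$\hat f_j=f_j+\sum_nn\,\bar g_{nj}e_n,\qquad \hat e_j=e_j+\sum_nn\,g_{nj}f_n .$$
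Since $w=\zeta/R+O(1)$, the remaining conditions are
$$\hat f_j=0\ \ (j<p),\qquad f_p+a\hat f_p=0,\qquad \hat e_j=0\ \ (j<k),\qquad e_k+b\hat e_k=0 .$$
After the coordinates of index $n$ are multiplied by $\sqrt n$, the matrix of the map $(f,e)\mapsto(\hat f_1,\dots,\hat f_p,\hat e_1,\dots,\hat e_k)$ is the complex conjugate of the matrix $M_{pk}$ in (A.2). Expanding the determinant of the system linearly in its two special rows gives (6.1). ∎

**Proof of Theorem 1.1.** We know that $R=R'$. Fix $p,q\ge1$, and let $z>0$ be small.

Join $1/2$ to $p+i\delta$ by a path in $\{|\operatorname{Im}\alpha|<2\delta\}\setminus\mathbb Z$. By Proposition 5.1 and analytic continuation along this path, $\xi_*=\xi_*'$ near $p+i\delta$. By (4.2),
$$\big(\alpha,\ z^{-p}\xi_*(\alpha+p,z),\ z\big)\in\mathcal B\cap\mathcal B'\qquad\text{for $\alpha$ near } i\delta. \tag{6.2}$$
On this curve, $\ell_-=-1/\alpha+O(z)$ and $z^p\ell_+=-\xi_0(\alpha+p)/\alpha+O(z)$. In particular, the curve is a graph over a neighbourhood of $\ell_-=i/\delta$.

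We continue it along the imaginary $\ell_-$-axis. Put
$$\ell_+=xz^{-p},\qquad \ell_-=iy,\qquad \alpha=\frac{z^p}{x}+\frac iy,\qquad \frac1\delta\le y\le z^{-q},$$
where $x$ ranges over a fixed compact annulus $\mathcal K$ centred at $0$. Divide the rows $m=0,\dots,p-1$ of $T$ by $z^m\ell_+$. For $1\le m\le q$, divide the row $-m$ by $1+z^my$.

By (4.4), every sequence of pairs $(z,y)$ with $z\to0$ has a subsequence along which the resulting operators converge in norm, uniformly for $x$ near $\mathcal K$. The limit depends on $x$ only through the row $p$, and it is affine in $x$. There are two cases.

*Case 1: $y$ has a finite limit.* Then $\alpha\to\alpha_0\in i(0,\delta]$. The limiting radial functions are $r^{\alpha_0+m}$ for $m<p$ and $r^{-\alpha_0-m}$ for $m>p$. For $m=p$, the function is $r^{-\alpha_0-p}+x\beta_p(\alpha_0)r^{\alpha_0+p}$. This is the problem of Lemma 4.1 with flux $\alpha_0+p$. Its only root is
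$$x=-R^{-2(p+\alpha_0)}/\beta_p(\alpha_0).$$

*Case 2: $y\to\infty$.* Then $\alpha\to0$. Along a subsequence there is $k\in\{1,\dots,q\}$ such that $z^{k-1}y\to\infty$ and $z^ky\to y_1\in[0,\infty)$. The limit is the problem of Lemma 6.1, with
$$a=x\beta_p(0)R^{2p},\qquad b=iy_1\beta_k(0)R^{2k}.$$
Since $b$ is purely imaginary and the Grunsky determinants are positive, there is exactly one root. It is given by
$$x\,\beta_p(0)R^{2p}=-\frac{\tau_{p-1,k-1}+b\,\tau_{p-1,k}}{\tau_{p,k-1}+b\,\tau_{pk}} . \tag{6.3}$$

All of these limiting roots, for both domains, lie in a compact subset of $\mathbb C\setminus\{0\}$. Choose $\mathcal K$ to contain this set in its interior.

Lemma 4.2 applies along each convergent subsequence. It follows that, for all small $z$ and every $y\in[1/\delta,z^{-q}]$, the operator $T$ has exactly one root $x(y)$ in $\mathcal K$, and that $x(y)$ is analytic in $y$. The same holds for the root $x'(y)$ attached to $\Omega'$. By (6.2), the two functions agree near $y=1/\delta$. So they agree on the whole interval.

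Now take $y=z^{1/2-q}$ and let $z\to0$. This is Case 2 with $k=q$ and $b=0$. From (6.3) we get
$$\frac{\tau_{p-1,q-1}}{\tau_{p,q-1}}=\frac{\tau'_{p-1,q-1}}{\tau'_{p,q-1}} .$$
Since $\tau_{0,q-1}=1$, induction on $p$ shows that all of the Grunsky determinants agree. Finally, $n|b_n|^2=\tau_{1,n-1}-\tau_{1n}$. ∎

**Remark 6.2.** The perimeter $L$ and $\int\kappa^2ds$ are given by heat invariants. If $L\int\kappa^2ds<9\pi^2$, then the Cauchy–Schwarz inequality gives $\int|\kappa|\,ds<3\pi$, and hence (1.1). For such an $\Omega$, Theorems 1.1 and 1.3 hold with $\Omega'$ an arbitrary analytic Jordan domain.

## 7. Domains with an axis of symmetry

A translation changes only $b_0$. The rotation through the angle $\theta$ replaces $b_n$ by $e^{i(n+1)\theta}b_n$, and the reflection in the real axis replaces $b_n$ by $\bar b_n$. For $n\ge1$, give $b_n$ the weight $n+1$ and $\bar b_n$ the weight $-n-1$. A monomial in these variables is *balanced* if its weight is zero.

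**Lemma 7.1.** *If $R=R'$ and every balanced monomial takes the same value on $\Omega$ and $\Omega'$, then the two domains are congruent.*

*Proof.* We have $|b_n|=|b_n'|$. By hypothesis, the map $n+1\mapsto b_n'/b_n$, defined when $b_n\ne0$, respects all additive relations. So it extends to a unitary character of a subgroup of $\mathbb Z$, and then to a character of $\mathbb Z$. Thus $b_n'=e^{i(n+1)\theta}b_n$ for some $\theta$ and all $n\ge1$. ∎

**Proof of Theorem 1.2.** By Carathéodory's kernel theorem [Po], each $b_n$ depends continuously on $t$. A balanced monomial is invariant under rotations and is conjugated by reflections. It is therefore real on every domain that has an axis of symmetry.

By Theorem 1.1, the modulus of the monomial does not depend on $t$, and neither does $R$. A continuous real function of constant modulus on $[0,1]$ is constant. So Lemma 7.1 applies. ∎

**Remark 7.2.** In a recent preprint, Zhou [Zh] proves that if two smooth convex domains with positive curvature are Dirichlet isospectral and one of them is analytic, then so is the other. With this result, Theorem 1.2 extends to families of smooth, positively curved, axially symmetric domains in which a single member is assumed to be analytic.

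**Proof of Theorem 1.3 under condition (1).** Write
$$\Big(1-\sum_{n\ge1}nb_nw^{-n-1}\Big)^{1/2}=1-\sum_{k\ge2}e_kw^{-k}.$$
The series of $1-\sqrt{1-t}$ has positive coefficients. So $e_k$ is a combination, with positive coefficients, of all of the monomials of weight $k$ in $b_1,b_2,\dots$. Parseval's identity gives
$$L=\int_{|w|=1}|\partial_w\Psi|\,|dw|=2\pi R\Big(1+\sum_k|e_k|^2\Big).$$

By Theorem 1.1, $R'=R$ and $|b_n'|=b_n$. Hence $|e_k'|\le e_k$. Since $L'=L$, equality holds for every $k$. Therefore the nonzero monomials of a given weight in the $b_n'$ all have the same argument. Every balanced monomial is thus non-negative on $\Omega'$, and so it equals its value on $\Omega$. We conclude with Lemma 7.1. ∎

## 8. Domains without symmetry

Let $K_n$ be the field generated over the real algebraic numbers by the real and imaginary parts of $b_1,\dots,b_n$. A complex number is *generic* over a real field if its real and imaginary parts are algebraically independent over that field.

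Lemma A.1 provides points $c_{p,n}\in K_{n-1}(i)$, with $c_{1,n}=0$, such that the Grunsky determinants determine the distances $|b_n-c_{p,n}|$. Thus, if $\Omega'\in\mathcal A$ has the same heat invariants as $\Omega$, then
$$|b_n-c_{p,n}|=|b_n'-c_{p,n}'|,\qquad 1\le p\le n. \tag{8.1}$$
We use only $p=1,2,3$.

**Proof of Theorem 1.3 under condition (2).**

**Step 1: the three centres are not collinear.** The transcendence degree of $K_n$ grows by at most $2$ at each step. By (2), it follows that $b_n$ is generic over $K_{n-1}$ for all large $n$.

By Lemma A.1, $c_{2,n}$ and $c_{3,n}$ are polynomials of degree at most two in $b_{n-1}$ over $K_{n-2}(i)$. Their quadratic coefficients are negative multiples of the conjugates of $b_{n-2}$ and of $b_{n-2}-c_{2,n-2}$, respectively. In particular, $c_{2,n}\ne0$ for large $n$.

Suppose that $n$ is large and $\operatorname{Im}(c_{2,n}\bar c_{3,n})=0$. This relation then holds identically in $b_{n-1}$. Its terms of top degree show that $0$, $b_{n-2}$ and $c_{2,n-2}$ are collinear, which contradicts the genericity of $b_{n-2}$. So $0$, $c_{2,n}$ and $c_{3,n}$ are not collinear for large $n$.

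**Step 2: the two configurations are isometric.** Let $F_n$ be the field generated by $K_n$ and $K_n'$. Square the equations (8.1), and subtract the one for $p=1$ from those for $p=2,3$. By Step 1, we can solve the resulting linear system when $n$ is large. We get $b_n=A(b_n')$, where $A$ is a real affine map with coefficients in $F_{n-1}$.

Hence the transcendence degree of $F_n$ eventually grows by at most $2$ at each step. It is at least $2n-C$. So there is $n_1$ such that both $b_n$ and $b_n'$ are generic over $F_{n-1}$ for $n\ge n_1$.

For these $n$, the identities $|A(x)-c_{p,n}|=|x-c_{p,n}'|$ hold for all $x\in\mathbb C$. Thus $A$ is an orthogonal linear map and $A(c_{p,n}')=c_{p,n}$. With $O_n=A^{-1}$, we have
$$b_n'=O_n(b_n),\qquad c_{2,n}'=O_n(c_{2,n}). \tag{8.2}$$
Genericity also gives the following principle for $n\ge n_1$.

> $(*)$ If $P$ and $P'$ are polynomials over $F_{n-1}(i)$ and $|P'(b_n')|=|P(b_n)|$, then $|P'(O_nx)|=|P(x)|$ for all $x\in\mathbb C$.

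**Step 3: partial convolutions.** For $1\le k\le q/2$, put
$$s_{q,k}=\sum_{j=k}^{q-k}b_jb_{q-j}.$$
Let $q$ be large. By Lemma A.1, the constant term of $c_{2,q+1}$, viewed as a polynomial in $b_q$, is $-s_{q,1}/2$. So (8.2) and $(*)$ with $x=0$ give $|s_{q,1}'|=|s_{q,1}|$.

For $k\le q/2-1$, we have
$$s_{q,k}=2b_kb_{q-k}+s_{q,k+1}.$$
This is a polynomial of degree at most one in the generic number $b_{q-k}$, with coefficients in $F_{q-k-1}(i)$. By descending induction on $k$, no $s_{q,k}$ vanishes.

Now apply $(*)$ for $k=1,2,\dots$ in turn. Taking $x=0$ gives $|s_{q,k+1}'|=|s_{q,k+1}|$. If $b_k\ne0$, comparing the roots of the two polynomials gives
$$s_{q,k+1}'/b_k'=O_{q-k}(s_{q,k+1}/b_k).$$
We divide this by $b'_{q-k}=O_{q-k}(b_{q-k})$. The ratio
$$\rho_{q,k}=\frac{s_{q,k+1}}{b_kb_{q-k}}$$
therefore satisfies $\rho'_{q,k}=\rho_{q,k}$ if $O_{q-k}$ is a rotation, and $\rho'_{q,k}=\bar\rho_{q,k}$ if $O_{q-k}$ is a reflection.

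**Step 4: conclusion.** For large $m$, the number $D_m=b_m^2/(b_{m-1}b_{m+1})$ is not real. We have
$$\rho_{2m,m-1}=D_m,\qquad \rho_{2m+2,m}=D_{m+1},\qquad \rho_{2m+1,m-1}=2D_mD_{m+1}.$$
By the first identity, $D_m$ is preserved or conjugated according to the orientation of $O_{m+1}$. By the other two, it is preserved or conjugated according to the orientation of $O_{m+2}$. Hence the orientation of $O_n$ is eventually constant. After reflecting $\Omega'$ if necessary, we may assume that $O_n$ is a rotation for all large $n$.

Then $D_m'=D_m$ for large $m$. So there are unimodular numbers $u$ and $v$, lying in some fixed $F_{n_2}(i)$, such that $b_n'=uv^nb_n$ for all large $n$.

Let $q$ be large. Start from the innermost sum and use $\rho_{q,k}'=\rho_{q,k}$. Descending induction on $k$ gives
$$s_{q,k}'=u^2v^qs_{q,k},\qquad b_k'b_{q-k}'=u^2v^q\,b_kb_{q-k}.$$
Here indices with $b_k=0$ cause no difficulty, since then $b_k'=0$ as well. It follows that $b_k'=uv^kb_k$ for every $k\ge1$.

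Finally, (8.2) gives $c_{2,q+1}'=uv^{q+1}c_{2,q+1}$. Both sides are polynomials in the generic number $b_q$ over $F_{q-1}(i)$. Comparing constant terms, we get $s_{q,1}'=uv^{q+1}s_{q,1}$, and so $u=v$. Thus $b_k'=v^{k+1}b_k$ for all $k\ge1$. Since $R=R'$, the domains are congruent. ∎

**Remark 8.1.** Let $V$ be a real vector space of sequences, of finite dimension $d$. The real and imaginary parts of the entries of a basis of $V$ generate a countable field. Suppose that the real and imaginary parts of the entries of a sequence $a$ are algebraically independent over this field. This holds almost surely if they are chosen independently with laws that have densities.

Then every sequence in $a+V$ satisfies (2), with $C=d$. So every domain of $\mathcal A$ in the family $a+V$ is spectrally determined within $\mathcal A$, and no parameter is exceptional.

Condition (2) also gives explicit examples. If $p_n$ is the $n$-th prime, the Lindemann–Weierstrass theorem shows that it holds for the convex domain with
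$$b_n=10^{-n}\big(e^{-\sqrt{p_{2n}}}+i\,e^{-\sqrt{p_{2n+1}}}\big).$$

## Appendix A. Faber polynomials and the Grunsky matrix

We refer to [Po] for the classical facts in this paragraph. The Faber polynomial $\Phi_n$ is the polynomial of degree $n$ such that
$$\Phi_n(\Psi(w))=w^n+n\sum_{j\ge1}g_{nj}w^{-j}. \tag{A.1}$$
The coefficient $g_{pq}$ is the sum of $b_{p+q-1}$ and a polynomial with rational coefficients in $b_1,\dots,b_{p+q-3}$. In particular,
$$g_{1q}=b_q,\qquad g_{2q}=b_{q+1}+\tfrac12\sum_{j=1}^{q-1}b_jb_{q-j}.$$
For a nonzero finite sum $P=\sum_nf_n\Phi_n$, Green's formula gives
$$\sum_nn|f_n|^2-\sum_jj\Big|\sum_nn\,g_{nj}f_n\Big|^2=\frac1\pi\int_\Omega|\partial_\zeta P|^2>0 .$$
Hence $\|G_{pq}\|<1$. The Hermitian matrix
$$M_{pq}=\begin{pmatrix}I&G_{pq}\\ G_{pq}^*&I\end{pmatrix} \tag{A.2}$$
is therefore positive definite, and its determinant $\tau_{pq}$ is positive.

**Lemma A.1.** *Let $p,q\ge1$ and $n=p+q-1$. There is a point $c_{p,n}\in K_{n-1}(i)$, given by a formula that does not depend on the domain, such that*
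$$pq\,\tau_{p-1,q-1}^2\,|b_n-c_{p,n}|^2=\tau_{p-1,q}\tau_{p,q-1}-\tau_{pq}\tau_{p-1,q-1}.$$
*We have $c_{1,n}=0$. If $p,q\ge2$, then $c_{p,n}$ is a polynomial of degree at most two in $b_{n-1}$ over $K_{n-2}(i)$. Its quadratic coefficient is a negative multiple of the conjugate of $b_{n-2}-c_{p-1,n-2}$. For $p=2$, its constant term is $-\frac12\sum_{j=1}^{q-1}b_jb_{q-j}$.*

*Proof.* Write
$$G_{pq}=\begin{pmatrix}G&\mathbf v\\ \mathbf u&\sqrt{pq}\,g_{pq}\end{pmatrix},\qquad G=G_{p-1,q-1}.$$
The Schur complement of $M_{p-1,q-1}$ in $M_{pq}$ is a positive $2\times2$ matrix $\Sigma_{pq}$. Its diagonal entries are $\tau_{p,q-1}/\tau_{p-1,q-1}$ and $\tau_{p-1,q}/\tau_{p-1,q-1}$, and its determinant is $\tau_{pq}/\tau_{p-1,q-1}$. Its upper right entry is
$$\sqrt{pq}\,g_{pq}+\mathbf u\,G^*(I-GG^*)^{-1}\mathbf v .$$
We define $c_{p,n}$ by setting this entry equal to $\sqrt{pq}\,(b_n-c_{p,n})$. Computing the determinant of $\Sigma_{pq}$ from its entries gives the stated identity. For $p=1$ the second term is absent, and so $c_{1,n}=0$.

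The coefficient $b_{n-1}$ occurs only in the last entries of $\mathbf u$ and $\mathbf v$. It occurs there linearly, with positive coefficients and without conjugation. So the quadratic coefficient of $c_{p,n}$ is a negative multiple of the last entry of $G^*(I-GG^*)^{-1}$.

This matrix is minus the lower left block of $M_{p-1,q-1}^{-1}$. Its last entry is therefore minus the lower left entry of $\Sigma_{p-1,q-1}^{-1}$. That number is a positive multiple of the conjugate of $b_{n-2}-c_{p-1,n-2}$.

For $p=2$ we have $\mathbf v=\sqrt q\,b_q$, and the last assertion follows from the formula for $g_{2q}$. ∎
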